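\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}^3}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bRm}{\mathbf{Rm}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
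\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\hnab}{\widehat\nabla}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \underline{\textit{#1}}}

\begin{document}

\title[Dispersion of large vacuum spacetimes]{Dispersion of large vacuum spacetimes with slowly decaying curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 83C05, Secondary 35B40, 35Q76, 53C21}

\begin{abstract}
We consider solutions of the Einstein vacuum equations in $3+1$ dimensions, of arbitrary size and without symmetry, which are foliated by non-collapsing constant mean curvature hypersurfaces ending at a fixed cut of null infinity. We show that if the length scale on which the curvature is bounded grows at any polynomial rate, however slow, then the spacetime converges to Minkowski space, with all edge-b-derivatives, and is future causally geodesically complete. If this scale merely grows faster than logarithmically, the metric still converges uniformly, and its energy decays at the sharp rate. Closeness to a background metric is not assumed in any norm.

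The proof rests on an identity which holds without any assumptions on curvature or collapse: the asymptotically hyperbolic mass of the slices behaves like a nonlinear conformal energy, and it can grow at most logarithmically in time.
\end{abstract}

\maketitle

\section{Introduction}
\label{SI}

This paper is concerned with the late-time behavior of large solutions of the Einstein vacuum equations. The theory of waves on asymptotically flat spacetimes developed by Hintz and Vasy \cite{HV} starts from a description of the metric at null infinity $\scri^+$ and at future timelike infinity $I^+$: after rescaling, it is an edge-b-metric which approaches a self-similar model. For vacuum metrics, descriptions of this kind come out of small data stability theorems. We prove that for solutions of any size, the Einstein equations upgrade a very weak form of curvature decay to such a description, with Minkowski space as the model.

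Write the Minkowski metric inside the future light cone as
\[
  \bg_0=\tau^2(-\dd T^2+\gamma),\qquad \tau=e^T=\sqrt{t^2-|x|^2},
\]
where $\gamma=\dd r^2+\sinh^2r\,g_{\Sph^2}$ is the metric of hyperbolic space $\Hyp$. The level sets of $\tau$ have mean curvature $3/\tau$, and they all end at the same cut of $\scri^+$. We study vacuum spacetimes with a foliation of the same kind.

\begin{definition}[Hyperboloidal CMC spacetimes]
\label{DefI}
  Let $\Sigma$ be a connected orientable $3$-manifold without boundary in which the complement of a compact set is identified with $\{r>r_0\}\subset\Hyp$. Denote the hyperbolic metric on this end by $b$. A \emph{hyperboloidal CMC spacetime} is a smooth Ricci-flat metric
  \[
    \bg=\tau^2\bigl(-N^2\,\dd T^2+g_T\bigr),\qquad \tau=e^T,\quad N>0,
  \]
  on $[0,\infty)_T\times\Sigma$, with the following properties.
  \begin{enumerate}
  \item The level sets $\Sigma_\tau$ of $\tau$ have mean curvature $3/\tau$.
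  \item For some $q>\frac32$, the tensors $g_T-b$ and $N-1$, and all their derivatives along $\pa_T$ and $\nabla^b$, are $\cO(e^{-qr})$ as $r\to\infty$, locally uniformly in $T$.
  \end{enumerate}
  We call the spacetime \emph{non-collapsing} if $\liminf_{\tau\to\infty}S(\tau)<\infty$, where $S(\tau)$ is the best constant in the scale-invariant inequality $\|\phi\|_{L^6}\leq S\|\dd\phi\|_{L^2}$ for $\phi\in C^\infty_c(\Sigma_\tau)$.
\end{definition}

The second condition is qualitative, as no uniformity is required when $T\to\infty$. We denote the connection and curvature of $\bg$ by $\bD$ and $\bRm$, and measure tensors in orthonormal frames containing the unit normal of $\Sigma_\tau$. We say that \emph{the curvature is bounded at scale $\lambda(\tau)$} if
\begin{equation}
\label{EqIScale}
  \sup_{\Sigma_\tau}|\bD^j\bRm|\leq C_j\,\lambda(\tau)^{-j-2}\qquad\text{for all }j\geq0\text{ and all large }\tau.
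\end{equation}

\begin{thm}[Any polynomial rate implies dispersion]
\label{ThmI}
  Let $\bg$ be a non-collapsing hyperboloidal CMC spacetime whose curvature is bounded at scale $\tau^\delta$ for some $\delta>0$. Then for large $T$ the slices can be identified with $\Hyp$, smoothly in $T$, so that
  \begin{equation}
  \label{EqIGauge}
    \bg=\tau^2\Bigl(-N^2\,\dd T^2+(\gamma+h)_{ij}(\dd y^i+Y^i\,\dd T)(\dd y^j+Y^j\,\dd T)\Bigr),
  \end{equation}
  where, for all $i,j\geq0$ and $\eps>0$,
  \begin{equation}
  \label{EqIDecay}
    \sup_{\Hyp}\bigl|\pa_T^i\nabla_\gamma^j(h,N-1,Y)\bigr|_\gamma\leq C_{ij\eps}\,\tau^{-1+\eps}.
  \end{equation}
  In particular, $|\bD^j\bRm|\leq C_{j\eps}\tau^{-3-j+\eps}$, the manifold $\Sigma$ is diffeomorphic to $\R^3$, and $\bg$ is future causally geodesically complete.
\end{thm}

For $\delta=1$, the hypothesis is the scale-invariant (type-III) bound on the curvature and its derivatives. For small $\delta$, it is far weaker than anything a perturbative argument could start from: the dimensionless curvature $\tau^2|\bRm|$ may a priori be as large as $\tau^{2-2\delta}$. Some growth of the scale has to be required, since the curvature of a black hole does not decay. Theorem~\ref{ThmI} thus excludes all intermediate behavior. There are no non-flat self-similar final states in this class, and no structures whose size grows like $\tau^\delta$ with $0<\delta<1$.

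\begin{rmk}[Relation to the edge-b-structure]
\label{RmkIeb}
  In Minkowski space we have $t\mp|x|=e^{T\mp r}$. Near $\scri^+\cap I^+$, one may therefore take $\rho_+=e^{r-T}$ and $x_{\scri}=e^{-r}$ as the boundary defining functions of \cite{HV}, and $\rho_+x_{\scri}=\tau^{-1}$. The edge-b-vector fields $\rho_+\pa_{\rho_+}$, $x_{\scri}\pa_{x_{\scri}}$, $x_{\scri}\pa_\omega$ form a uniformly bounded frame for $\dd T^2+\gamma$. Hence \eqref{EqIDecay} says that $\tau^{-2}\bg$ is an edge-b-metric which agrees with $\tau^{-2}\bg_0$ up to $\cO(\rho_+^{1-\eps}x_{\scri}^{1-\eps})$, together with all edge-b-derivatives. This is the decay demanded of an admissible metric in \cite{HV}, with $2\ell_{\scri}=\ell_+=1-\eps$. (The definition there asks in addition for b-regularity of the error term, which we do not prove.)
\end{rmk}

At the level of the energy, logarithmic growth of the scale is enough. Let $\tau(g+\sigma)$ be the second fundamental form of $\Sigma_\tau$, so $\sigma$ is its rescaled trace-free part.

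\begin{thm}[Uniform convergence and sharp energy decay]
\label{ThmILog}
  Let $\bg$ be a non-collapsing hyperboloidal CMC spacetime whose curvature is bounded at a scale $\lambda(\tau)$ with $\lambda(\tau)/\log\tau\to\infty$. Then for large $T$ the metric can be put into the form \eqref{EqIGauge} on $\Hyp$, with $\sup|(h,N-1,Y)|\leq C_\eps\tau^{-\frac13+\eps}$ for all $\eps>0$. Moreover, the quantity
  \begin{equation}
  \label{EqIEta}
    \eta:=\|(h,N-1,Y)\|_{H^1(\Hyp)}+\|\sigma\|_{L^2(\Hyp)}
  \end{equation}
  either vanishes for all large $\tau$, or satisfies $\eta=\tau^{-1+o(1)}$.
\end{thm}

In both results, the smallness is supplied by the following a priori estimate. Let $m(\tau)$ be the asymptotically hyperbolic mass of the Riemannian manifold $\Sigma_\tau$, in physical units; see \eqref{EqMCharges} below.

\begin{thm}[Evolution of the hyperbolic mass]
\label{ThmIMass}
  For every hyperboloidal CMC spacetime, there are a constant $E_B$ and a function $m_N(\tau)\geq0$ so that
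  \[
    \tau\frac{\dd m}{\dd\tau}=E_B-m_N.
  \]
  Consequently, $0\leq m(\tau)\leq m(1)+E_B\log\tau$.
\end{thm}

Here $E_B$ is the charge of the time translation at the cut, that is, the Bondi energy (cf.\ \cite{CJL}), and $m_N$ is the Komar-type mass read off from the lapse. Theorem~\ref{ThmIMass} involves no assumption on curvature or collapse, so it applies also when a black hole forms, as long as the foliation persists.

\begin{rmk}[Scope]
\label{RmkIScope}
  These are theorems about global solutions: the existence of the foliation is a hypothesis. (See \cite{AI} for the construction of CMC hypersurfaces ending on $\scri^+$.) The condition $q>\frac32$ is the usual one for the mass to be defined, and it restricts the cut; the spherically symmetric CMC slices of Schwarzschild have $q=3$. We do not know whether \eqref{EqIDecay} holds when the curvature tends to zero without a rate; see Remark~\ref{RmkREnd}.
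\end{rmk}

\subsection{Prior work on large dispersive solutions}

Small perturbations of Minkowski space disperse, by the work of Friedrich \cite{Fri} and Christodoulou--Klainerman \cite{CK}; see also \cite{LR}, and \cite{Shen} for data with borderline decay. For small perturbations of $\bg_0$ on the slices used here, see Wang--Yuan \cite{WY}. For large solutions without symmetry, Luk--Oh \cite{LO} prove stability under the assumption that the background already approaches Minkowski space, in suitable coordinates, at essentially the rates of linear waves. The issue addressed here is why a large solution should have such decay to begin with.

The closest results on that question are for compact slices. Fischer--Moncrief \cite{FM} found that the rescaled volume is monotone along the CMC flow. Anderson \cite{And}, Reiris \cite{Rei}, and Lott \cite{Lott} combine this with scale-invariant bounds on the curvature, or on Bel--Robinson energies, to obtain convergence of non-collapsed regions to Lorentz cones. Scale-invariance provides the compactness in these arguments, and it is what we dispense with. Dahl--Kr\"oncke--McCormick \cite{DKM} extended the volume monotonicity to asymptotically hyperbolic slices; we use a version of it in \S\ref{SE}, together with a corrected energy as in Andersson--Moncrief \cite{AM}. Their volume-renormalized mass is a different quantity from $m(\tau)$, and we have not found Theorem~\ref{ThmIMass} in the literature.

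The use of Witten's spinors \cite{Wit} to bound curvature by mass goes back to Bray--Finster \cite{BF}; see also \cite{ABK} for stability of the Euclidean positive mass theorem under isoperimetric and curvature bounds. Our construction of a nearby hyperbolic metric is a low regularity relative of Tian's integral pinching theorem, for which see \cite{HJ}.

\subsection{From the mass to smooth convergence}

In Minkowski space, the unit normal of $\Sigma_\tau$ multiplied by $\cosh r$ equals $\frac12(\pa_t+\tau^{-2}K_0)$, where $K_0=(t^2+|x|^2)\pa_t+2tx\cdot\pa_x$ is Morawetz's conformal vector field. Thus $\tau^2(2m-E_B)$ is an analogue of the conformal energy. Unlike the Bondi energy, $m$ is an invariant of the Riemannian geometry of a slice, and it can be used to control that geometry.

The rescaled metric $g=g_T$ has mass $\cO(\tau^{-1}\log\tau)$, and it is regular at the very small scale $\ell=\lambda/\tau$. The mass is therefore small compared to $\ell$, which is the scale-invariant condition under which we can show that $g$ is uniformly close to a hyperbolic metric. This yields $\eta^2\lesssim\tau^{-1}\log\tau$, but no smallness in $C^1$.

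Next, the volume identity is exact, and equipartition of energy only needs smallness in $L^\infty\cap W^{1,3}$. Together they double the rate of decay, giving $\eta\lesssim\tau^{-1+\eps}$. When $\lambda=\tau^\delta$, the frequencies present are essentially at most $\ell^{-1}=\tau^{1-\delta}$, so the perturbation is now small in spaces slightly stronger than $H^2$. Strichartz estimates then show that each derivative lost in Duhamel's formula costs $\tau^{1-\delta}$, while each quadratic interaction gains $\tau^{-1}$. This allows for an iteration which removes all growth of derivatives.

\subsection{Outline of the paper}

Theorem~\ref{ThmIMass} is proved in \S\ref{SM}. In \S\ref{SG} we construct the hyperbolic background and the gauge \eqref{EqIGauge}. Theorem~\ref{ThmILog} is proved in \S\ref{SE}, and Theorem~\ref{ThmI} in \S\ref{SR}.

\section{The mass of the slices}
\label{SM}

We record the Einstein equations in \S\ref{SsMEq}, derive the evolution of the mass in \S\ref{SsMEv}, and recall Witten's identity in \S\ref{SsMW}. Throughout the paper, $\Delta=\tr\nabla^2$, the symbol $*$ denotes contractions of tensor products, $H^\infty=\bigcap_jH^j$, and $\|\cdot\|_p$ is the $L^p$-norm.

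\subsection{The equations}
\label{SsMEq}

Put
\[
  n=N-1,\qquad \sE=\Ric(g)+2g,\qquad \sG=\sE-\tfrac12(\tr\sE)g.
\]
Inserting the metric $\tau^2g$ and the second fundamental form $\tau(g+\sigma)$ into the ADM equations gives
\begin{gather}
\label{EqMCon}
  \tr\sigma=0,\qquad \dv\sigma=0,\qquad R_g+6=|\sigma|^2,\qquad (\Delta-3)n=N|\sigma|^2,\\
\label{EqMEvo}
  \pa_Tg=2ng+2N\sigma,\qquad
  \pa_T\sigma=\nabla^2n-ng-N\sE-(1+N)\sigma+2N\sigma\circ\sigma,
\end{gather}
with all operations taken with respect to $g$. The maximum principle gives $0<N\leq1$. The tensors $n$, $\sigma$, $\sE$ are $\cO(e^{-qr})$ with all derivatives, and hence lie in $H^\infty$.

\subsection{Evolution of the mass}
\label{SsMEv}

In this subsection, derivatives, traces and surface measures refer to $b$. Let $V=\cosh r$, so $\nabla^2V=Vb$. For a symmetric $2$-tensor $e$, set
\[
  \UU(e)=V(\dv e-\dd\tr e)-e(\nabla V,\cdot)+(\tr e)\,\dd V.
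\]
Then $\dv\UU(e)=VR'(e)$, where $R'(e)=\dv\dv e-\Delta\tr e+2\tr e$ is the linearization of the scalar curvature at $b$. Note that $\UU(nb)=-2(V\,\dd n-n\,\dd V)$. Writing $\oint$ for the integral over the sphere of radius $r$, we define
\begin{equation}
\label{EqMCharges}
\begin{gathered}
  \sm=\lim_{r\to\infty}\oint\UU(g-b)(\pa_r),\qquad
  \spp=\lim_{r\to\infty}\oint2\sigma(\nabla V,\pa_r),\qquad
  \sm_N=-\lim_{r\to\infty}\oint2\,\UU(nb)(\pa_r),\\
  m=\frac{\tau\sm}{16\pi},\qquad E_B=\frac{\tau(\sm-\spp)}{16\pi},\qquad m_N=\frac{\tau\sm_N}{16\pi}.
\end{gathered}
\end{equation}
By \eqref{EqMCon}, the divergences of the three $1$-forms are $\cO(e^{(1-2q)r})$. This is integrable since $q>\frac32$, so the limits exist, locally uniformly in $T$. The number $\sm$ is the mass of $(\Sigma,g)$ in the sense of \cite{Wang,CH}.

\begin{proof}[Proof of Theorem~\ref{ThmIMass}]
  Let $\sG'$ be the linearization of $\sG$ at $b$. On each sphere we have
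  \begin{equation}
  \label{EqMHerz}
    \oint\sG'(e)(\nabla V,\pa_r)=-\frac12\oint\UU(e)(\pa_r)
  \end{equation}
  (cf.\ \cite{Her}). Indeed, extend $e$ to the enclosed ball in $\Hyp$. The Bianchi identity gives $\dv\sG'(e)=0$, and so $\dv(\sG'(e)(\nabla V,\cdot))=V\tr\sG'(e)=-\frac12VR'(e)$.

  Let us write `$\equiv$' for equality modulo terms which are $\cO(e^{-2qr})$ with all derivatives; such terms do not contribute to the limits in \eqref{EqMCharges}. We have $\pa_Tg\equiv2nb+2\sigma$, and $\dv\sigma\equiv0$, $\tr\sigma\equiv0$. Therefore
  \[
    \pa_T\sm=-\sm_N-\spp.
  \]
  Next, $\sE\equiv\sG\equiv\sG'(g-b)$ by the scalar constraint. The formula for a conformal variation and the lapse equation give
  \[
    \sG'(nb)=-\tfrac12\nabla^2n+\tfrac12(\Delta n)b-nb\equiv-\tfrac12(\nabla^2n-nb).
  \]
  Hence $\pa_T\sigma\equiv-\sG'(g-b+2nb)-2\sigma$, and \eqref{EqMHerz} yields
  \[
    \pa_T\spp=\sm-\sm_N-2\spp.
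  \]
  (To justify differentiating the limits, integrate in $T$ on a fixed sphere and use the locally uniform convergence.) Subtracting, we find $\pa_T(\sm-\spp)=-(\sm-\spp)$, so $E_B$ is constant. Furthermore, $\pa_T(\tau\sm)=\tau(\sm-\spp)-\tau\sm_N$, which is the asserted identity.

  Finally, let $f(r)=\int_{\Sph^2}n/V$. Then $\sm_N=\lim4\cosh^2r\sinh^2r\,f'(r)$. Since $f\leq0$ and $f\to0$, we have $f'\geq0$ along a sequence $r\to\infty$, and so $\sm_N\geq0$. The inequality $m\geq0$ is the positive mass theorem, see \eqref{EqMWitten} below.
\end{proof}

\subsection{Witten's identity}
\label{SsMW}

Fix a slice and a spin structure. The spinor bundle has rank two and carries a parallel unit volume form, denoted $\det$. With the convention $X\cdot X\cdot=-|X|^2$, put
\[
  \hnab_X=\nabla_X+\tfrac i2X\cdot{}.
\]
This connection preserves $\det$. On $\Hyp$ it is flat, and there is a pair $\Psi_0$ of $\hnab$-parallel spinors with $\det\Psi_0=1$ and $|\Psi_0|^2=2\cosh r$. We transplant $\Psi_0$ to the end of $(\Sigma,g)$ by the standard isometry of spinor bundles, and cut it off.

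We use the following result, which is the content of the spinorial proof of the positive mass theorem \cite[Theorem~4.1 and its proof]{CH}; see also \cite{AD,Wang}. For a complete metric with the above asymptotics, $R_g\geq-6$, and $V(R_g+6)\in L^1$, there is a smooth pair of spinors $\Psi=(\psi_1,\psi_2)$ with $\Psi-\Psi_0\in H^1$ which solves $\sum_je_j\cdot\hnab_{e_j}\Psi=0$ and satisfies
\begin{equation}
\label{EqMWitten}
  \int_\Sigma\Bigl(|\hnab\Psi|^2+\tfrac14(R_g+6)|\Psi|^2\Bigr)\dd g=\tfrac12\sm.
\end{equation}
By interior elliptic estimates, $\Psi-\Psi_0\to0$ at infinity. Set
\[
  w=|\Psi|^2,\qquad \mu=|\hnab\Psi|^2,\qquad f=\det\Psi.
\]
The Lichnerowicz formula gives $\Delta w=3w+2\mu+\frac12(R_g+6)w$. Together with the definition of $\hnab$, this implies
\begin{equation}
\label{EqMPtwise}
  \Delta w\geq3w,\qquad |\dd w|\leq w+2\sqrt{w\mu},\qquad |f|\leq\tfrac12w,\qquad |\dd f|\leq\sqrt{w\mu}.
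\end{equation}
Finally, the curvature $\widehat R$ of $\hnab$ satisfies $\sum_je_j\cdot\widehat R(X,e_j)=-\frac12\sE(X)\cdot{}$, and therefore
\begin{equation}
\label{EqMRicci}
  w\,\sE(X,Z)=-2\sum_j\Re\bigl\la e_j\cdot(\hnab^2_{X,e_j}-\hnab^2_{e_j,X})\Psi,\ Z\cdot\Psi\bigr\ra.
\end{equation}

\section{Construction of a hyperbolic background}
\label{SG}

In this section and the next, we make the assumptions of Theorem~\ref{ThmILog}. Since \eqref{EqIScale} persists when $\lambda$ is decreased, we may assume that $1\leq\lambda\leq\tau^{1/2}$. Put
\[
  \ell=\lambda/\tau,\qquad \varepsilon=\sm/\ell=16\pi m/\lambda.
\]
Then $\ell\to0$, and $\varepsilon\to0$ by Theorem~\ref{ThmIMass}.

Fix a number $S_0>\liminf S(\tau)$ which is at least twice the Sobolev constant of $\Hyp$. In \S\S\ref{SsGReg}--\ref{SsGEin} we work on a single slice $(\Sigma,g)$ on which $S\leq S_0$ and on which $\ell$ and $\varepsilon$ are sufficiently small. Constants depend only on $S_0$ and on the $C_j$ in \eqref{EqIScale}. The time dependence is restored in \S\ref{SsGGauge}.

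\subsection{Regularity at scale \texorpdfstring{$\ell$}{l}}
\label{SsGReg}

The Sobolev inequality implies $\vol B(x,s)\geq cs^3$ for all $s>0$, see \cite{Heb}. If a tensor $u\in H^1$ satisfies $|\nabla u|\leq C/\ell$, then $|u|\geq\frac12\|u\|_\infty$ on some ball of radius $c\ell\|u\|_\infty$. Comparing with $\|u\|_6\leq S_0\|\nabla u\|_2$, we get the first part of
\begin{equation}
\label{EqGInterp}
  \|u\|_\infty^3+\|\nabla u\|_3^3\leq C\ell^{-1}\|\nabla u\|_2^2;
\end{equation}
the second part is immediate.

\begin{lemma}[Bounded geometry]
\label{LemmaGReg}
  The injectivity radius of $g$ is at least $c\ell$, and for all $j\geq0$,
  \[
    |\nabla^jN|+\ell|\nabla^j\sigma|+\ell^2|\nabla^j\sE|\leq C_j'\ell^{-j}.
  \]
\end{lemma}
\begin{proof}
  Rescale $\bg$ by $\lambda^{-2}$. Then all $\bD^j\bRm$ are bounded on the slice, whose induced metric is $\ell^{-2}g$ and whose mean curvature is $H=3\ell$. Its second fundamental form $K$ obeys Simons' identity
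  \[
    \Delta K=|K|^2K-HK\circ K+\bRm*K+\bD\bRm*1.
  \]
  Thus $\frac12\Delta|K|^2\geq|K|^4-C(|K|^3+|K|)$. As $|K|\to\sqrt3\,\ell$ at infinity, the maximum principle gives $|K|\leq C$. The Gauss equation now bounds the curvature of the slice, and the volume bound gives a lower bound for the injectivity radius \cite{CGT}. Tangential derivatives of the components of $\bD^j\bRm$ are of the form $\bD^{j+1}\bRm+K*\bD^j\bRm$. Interior elliptic estimates in harmonic coordinates, applied to Simons' identity and the Gauss equation, therefore bound all derivatives of $K$ and of the curvature inductively. The bounds for $N$ follow from the lapse equation and $0<N\leq1$.
\end{proof}

\subsection{Control of the curvature by the mass}
\label{SsGSpin}

In order to use \eqref{EqMRicci}, we need a lower bound for $w$.

\begin{lemma}[Nondegeneracy of the spinors]
\label{LemmaGSpin}
  We have $w\geq\frac14$ and $|\hnab\Psi|\leq C\ell^{-1}|\Psi|$ on $\Sigma$.
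\end{lemma}
\begin{proof}
  \pfstep{A gradient bound.} Let $x\in\Sigma$, and let $A$ be the average of $|\Psi|$ over $B=B(x,c\ell)$. Interior estimates for the Dirac equation give $|\nabla\Psi|\leq CA/\ell$ on the ball of half the radius. By \eqref{EqMPtwise}, we have $|\dd|\Psi||\leq\frac12|\Psi|+\sqrt\mu$. The Poincar\'e inequality and \eqref{EqMWitten} then bound the average of $||\Psi|-A|$ over $B$ by $C(\ell A+\varepsilon^{1/2})$. Averaging over $B(x,\vartheta\ell)$ for small $\vartheta>0$, we obtain
  \[
    A\leq|\Psi(x)|+C\vartheta A+C\vartheta^{-3}(\ell A+\varepsilon^{1/2}).
  \]
  Fix $\vartheta$ small. For small $\ell$ and $\varepsilon$, it follows that $A\leq2|\Psi(x)|+1$, and hence
  \begin{equation}
  \label{EqGGrad}
    |\nabla\Psi|\leq C\ell^{-1}(1+|\Psi|).
  \end{equation}

  \pfstep{A Hardy inequality for the determinant.} Let $X=(1+w)^{-2}\nabla w$. Since $|\dd w|^2\leq\frac54w^2+20w\mu$, we get from \eqref{EqMPtwise}
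  \[
    \dv X\geq\frac{\frac12w-40\mu}{(1+w)^2}.
  \]
  Near infinity, $|f-1|^2\leq C(1+w)|\Psi-\Psi_0|^2$. Therefore $I:=\int|f-1|^2w(1+w)^{-2}$ is finite, and $|f-1|^2X\in L^1$. We may thus multiply by $|f-1|^2$ and integrate by parts. Using $|f-1|\leq1+w$, this gives
  \[
    \tfrac12I\leq40\int\mu+2\int|f-1|\,|\dd f|\,|X|\leq44\int\mu+2I^{1/2}\Bigl(\int\mu\Bigr)^{1/2},
  \]
  so $I\leq C\sm$. On the set $\{\frac12\leq w\leq1\}$ we have $|f-1|\geq\frac12$, so this set has volume at most $C\sm$.

  \pfstep{Conclusion.} Let $\phi=\zeta(w)$, where $\zeta$ is smooth, equal to $1$ on $[0,\frac12]$, and equal to $0$ on $[1,\infty)$. Then $\phi$ has compact support, and $\|\dd\phi\|_2^2\leq C\sm$ by the volume bound and \eqref{EqMPtwise}. Suppose that $w(x)<\frac14$ at some point. By \eqref{EqGGrad}, we then have $\phi=1$ on a ball of radius $c\ell$, so $c\ell\leq\|\phi\|_6^2\leq C\sm$. This is impossible for small $\varepsilon$. Thus $w\geq\frac14$, and the second claim follows from \eqref{EqGGrad}.
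\end{proof}

Put $\omega=\sqrt{\mu/w}$. Lemmas~\ref{LemmaGReg} and \ref{LemmaGSpin}, together with \eqref{EqMWitten} and $R_g+6=|\sigma|^2$, give
\begin{equation}
\label{EqGSmall}
  \|\omega\|_2^2+\|\sigma\|_2^2\leq C\sm,\qquad \|\omega\|_3^3+\|\sigma\|_3^3\leq C\varepsilon.
\end{equation}
Divide \eqref{EqMRicci} by $w$ and apply the Leibniz rule. This expresses $\sE$ as the divergence of a tensor of size $\cO(\omega)$ plus a tensor of size $\cO(\omega+\omega^2)$. Hence, for $\phi\in H^1\cap L^\infty$,
\begin{equation}
\label{EqGWeak}
  \Bigl|\int\la\sE,\phi\ra\Bigr|\leq C\int\Bigl(\omega\bigl(|\nabla\phi|+|\phi|\bigr)+\omega^2|\phi|\Bigr).
\end{equation}

\subsection{Solution of the Einstein--DeTurck equation}
\label{SsGEin}

On symmetric $2$-tensors, define
\[
  Lk=-\Delta k-2k+2(\tr k)g,\qquad \beta k=\dv k-\tfrac12\dd\tr k.
\]
In three dimensions, the curvature tensor differs from that of constant curvature $-1$ by $\sE*g$. Commuting derivatives as in \cite{Koi} therefore gives
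\begin{equation}
\label{EqGKoiso}
  \la Lk,k\ra=\tfrac12\|\nabla_ik_{jl}-\nabla_jk_{il}\|_2^2+\|\dv k\|_2^2+\|k\|_2^2+\|\tr k\|_2^2+\int\sE*k*k.
\end{equation}
We also have $\la Lk,k\ra\geq\|\nabla k\|_2^2-2\|k\|_2^2$. For a hyperbolic metric, it follows that
\begin{equation}
\label{EqGCoerc}
  \la Lk,k\ra\geq\|k\|_2^2,\qquad \la Lk,k\ra\geq\tfrac14\|k\|_{H^1}^2.
\end{equation}
For our metric $g$, the same bounds hold up to an error $C\varepsilon^{1/3}\|k\|_{H^1}^2$, by \eqref{EqGSmall}, \eqref{EqGWeak}, and the H\"older and Sobolev inequalities.

\begin{prop}[A nearby hyperbolic metric]
\label{PropGEin}
  There is a tensor $k\in H^\infty$ so that $(\Sigma,g+k)$ is isometric to $\Hyp$, so that $\beta_{g+k}k=0$, and so that
  \begin{equation}
  \label{EqGEinEst}
    \|k\|_{H^1}^2\leq C\sm,\qquad \|k\|_\infty+\|\nabla k\|_3\leq C\varepsilon^{1/3},\qquad |\nabla^jk|\leq C'_j\ell^{-j}.
  \end{equation}
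\end{prop}
\begin{proof}
  Write $\gamma=g+k$, and let $W$ be the $\gamma$-trace of the difference $\nabla^\gamma-\nabla^g$ of the connections. Thus $W=0$ if and only if $\beta_\gamma k=0$. By the standard formula for the Ricci--DeTurck operator \cite[Lemma~2.1]{Shi}, the expression $-2\Ric(\gamma)-4\gamma+\cL_W\gamma$ equals $\cF_1(k)$, where
  \[
    \cF_t(k)=-Lk+(\gamma^{ab}-g^{ab})\nabla_a\nabla_bk+\phi_1(k)*\nabla k*\nabla k+\phi_2(k)*k*k+t\,\phi_3(k)*\sE.
  \]
  Here, derivatives refer to $g$, and the $\phi_i$ are universal smooth functions. We solve $\cF_t(k)=0$ by continuity in $t\in[0,1]$.

  \pfstep{The linearization.} Suppose that $k\in H^\infty$ satisfies
  \begin{equation}
  \label{EqGBall}
    \|k\|_\infty+\|\nabla k\|_3\leq\eps_1.
  \end{equation}
  In $\la\cF_t'(k)\dot k,\dot k\ra$, integrate by parts in all terms with second derivatives of $k$ or $\dot k$, and use \eqref{EqGWeak} for the term with $\sE$. Apart from $-\la L\dot k,\dot k\ra$, the result is bounded by
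  \[
    C\eps_1\|\dot k\|_{H^1}^2+C\int\Bigl(\chi\,|\dot k|\bigl(|\nabla\dot k|+|\dot k|\bigr)+\chi^2|\dot k|^2\Bigr),\qquad \chi=|\nabla k|+\omega.
  \]
  Since $\|\chi\|_3\leq\eps_1+C\varepsilon^{1/3}$, we can fix $\eps_1>0$ so that, for small $\varepsilon$,
  \begin{equation}
  \label{EqGLin}
    -\la\cF_t'(k)\dot k,\dot k\ra\geq\tfrac18\|\dot k\|_{H^1}^2.
  \end{equation}
  By the Lax--Milgram lemma and elliptic regularity, $\cF_t'(k)\colon H^{j+2}\to H^j$ is an isomorphism. As \eqref{EqGBall} is a convex condition, $\cF_t(k)=0$ has at most one solution satisfying it.

  \pfstep{A priori estimates.} Suppose that $\cF_t(k)=0$, that \eqref{EqGBall} holds, and that $\ell\|\nabla k\|_\infty\leq1$. Interior elliptic estimates at scale $\ell$ give $|\nabla^jk|\leq C_j'\ell^{-j}$. Integrating \eqref{EqGLin} along the segment from $0$ to $k$, and using \eqref{EqGWeak}, we find
  \[
    \tfrac18\|k\|_{H^1}^2\leq|\la\cF_t(0),k\ra|\leq C\|\omega\|_2\|k\|_{H^1}+C\|\omega\|_2^2.
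  \]
  Thus $\|k\|_{H^1}^2\leq C\sm$, and \eqref{EqGInterp} gives the remaining bound in \eqref{EqGEinEst}. Moreover, $\|\nabla k\|_\infty^2\leq C\|k\|_\infty\|\nabla^2k\|_\infty\leq C\varepsilon^{1/3}\ell^{-2}$. For small $\varepsilon$, both assumed inequalities are therefore strict.

  The set of $t$ for which such a solution exists contains $0$, and it is open by the implicit function theorem. It is also closed: a sequence of solutions has a locally smooth subsequential limit which obeys \eqref{EqGEinEst}, and this limit lies in $H^\infty$ by elliptic regularity since $\sE\in H^\infty$. We obtain a solution for $t=1$.

  \pfstep{Vanishing of $W$.} We have $\Ric(\gamma)+2\gamma=\frac12\cL_W\gamma$. The Bianchi identity gives $\Delta_\gamma W+\Ric(\gamma)W=0$. With all operations now referring to $\gamma$, it follows that
  \[
    \|\nabla W\|_2^2+2\|W\|_2^2=\int\la\nabla_WW,W\ra\leq C\|W\|_3\|\nabla W\|_2^2.
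  \]
  Since $\|W\|_3\leq C\varepsilon^{1/3}$, we conclude that $W=0$. Thus $\gamma$ is a complete hyperbolic metric.

  \pfstep{Topology.} The closed end $\{r\geq r_0+1\}$ is simply connected, so its preimage in the universal cover $\Hyp$ is a disjoint union of copies of it. Each copy is a closed noncompact domain bounded by a sphere, and hence contains the complement of a compact set. There can therefore be only one copy, and the covering is trivial.
\end{proof}

\subsection{The gauge}
\label{SsGGauge}

We now apply Proposition~\ref{PropGEin} at all late times. In what follows, we write $v=(h,n,Y)$.

\begin{prop}[Bianchi gauge]
\label{PropGGauge}
  For $T\geq T_0$, with $T_0$ large, the metric can be put into the form \eqref{EqIGauge} on $(\Hyp,\gamma)$, with $\beta_\gamma h=0$. The tensors $v$ and $\sigma$ are smooth functions of $T$ with values in $H^\infty$. With derivatives and norms referring to $\gamma$, we have
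  \begin{gather}
  \label{EqGDer}
    |\nabla^jv|+\ell|\nabla^j\sigma|\leq C_j'\ell^{-j}\qquad(j\geq0),\\
  \label{EqGTheta}
    \theta:=\|v\|_\infty+\|v\|_{W^{1,3}}+\|\sigma\|_3\leq C\varepsilon^{1/3}.
  \end{gather}
\end{prop}
\begin{proof}
  Choose $T_0$ so that $S\leq S_0$ at $T_0$, and so that $\ell$ and $\varepsilon$ are small for all $T\geq T_0$. At any time $T\geq T_0$ at which $S\leq S_0$, Proposition~\ref{PropGEin} shows that $g$ is uniformly close to a copy of $\Hyp$, and hence that $S<S_0$. Since $S$ is continuous, we have $S\leq S_0$ for all $T\geq T_0$.

  We thus obtain hyperbolic metrics $\gamma_T=g_T+k_T$. By the implicit function theorem and the uniqueness of solutions satisfying \eqref{EqGBall}, $k_T$ is smooth in $T$ with values in $H^\infty$. At a hyperbolic metric, we have
  \begin{equation}
  \label{EqGIdent}
    \beta\cL_Z\gamma=(\Delta-2)Z,\qquad \sE'(e)=\tfrac12Le\quad\text{if }\beta e=0,
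  \end{equation}
  where $\sE'$ is the linearization of $\sE$. Define $Z\in H^\infty$ by $(\Delta-2)Z=\beta\pa_T\gamma_T$. Then $e=\pa_T\gamma_T-\cL_Z\gamma_T$ satisfies $\beta e=0$ and $\sE'(e)=0$, so $e=0$ by \eqref{EqGCoerc}. Pulling back by the flow of $-Z$ makes $\gamma_T=\gamma$ independent of $T$. It produces the form \eqref{EqIGauge}, where $h$ and $Y$ are the pullbacks of $-k$ and $-Z$. The equations \eqref{EqMEvo} acquire the additional terms $\cL_Yg$ and $\cL_Y\sigma$.

  For $h$ and $\sigma$, the estimates follow from Lemma~\ref{LemmaGReg}, \eqref{EqGSmall}, and \eqref{EqGEinEst}. For $n$, we have \eqref{EqGDer} by Lemma~\ref{LemmaGReg}, and multiplying the lapse equation by $n$ gives $\|n\|_{H^1}^2\leq C\sm$. Differentiating $\beta h=0$ in $T$ gives
  \begin{equation}
  \label{EqGShift}
    (\Delta-2)Y+\beta\cL_Yh=-\beta(2ng+2N\sigma).
  \end{equation}
  Now $\|\cL_Yh\|_2\leq C(\|h\|_\infty+\|\nabla h\|_3)\|Y\|_{H^1}$, so pairing \eqref{EqGShift} with $Y$ yields $\|Y\|_{H^1}^2\leq C\sm$. In particular, $\ell^{-1/2}\|Y\|_6\leq C$. Since $h$ is small, the system \eqref{EqGShift} is elliptic, and interior estimates at scale $\ell$ give \eqref{EqGDer} for $Y$. Finally, \eqref{EqGInterp} gives \eqref{EqGTheta} for $n$ and $Y$.
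\end{proof}

\section{Decay of the energy}
\label{SE}

From now on, $\nabla$, $\Delta$, $L$, traces, and norms refer to $\gamma$ unless indicated otherwise. We first write the Einstein equations as a perturbation of a linear system, and then express the renormalized volume as an energy.

\subsection{Structure of the equations}

\begin{definition}[Nonlinear terms]
\label{DefEQ}
  A \emph{factor of weight $j$} is a component of $\nabla^jv$ (for $j\geq0$) or of $\nabla^{j-1}\sigma$ (for $j\geq1$). We write $\cQ_d$ for any finite sum of expressions $\phi(h)*u_1*\dots*u_p$, where $\phi$ is a universal smooth function, $p\geq2$, and the $u_i$ are factors of total weight at most $d$.
\end{definition}

Note that $\nabla\cQ_d=\cQ_{d+1}$. By \eqref{EqGIdent}, we have $\sE=\frac12Lh+\cQ_2$, and the momentum constraint gives $\beta\sigma=\cQ_2$. The equations \eqref{EqMCon}, \eqref{EqMEvo}, and \eqref{EqGShift} therefore read
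\begin{gather}
\label{EqEEvo}
\begin{alignedat}{2}
  \pa_Th&=2\sigma+F_1,&\qquad F_1&=2n\gamma+\cL_Y\gamma+\cQ_1,\\
  \pa_T\sigma&=-2\sigma-\tfrac12Lh+F_2,&\qquad F_2&=\nabla^2n-n\gamma+\cQ_2,
\end{alignedat}\\
\label{EqEEll}
  (\Delta-3)n=\cQ_2,\qquad (\Delta-2)Y=\dd n+\cQ_2,\qquad (\Delta-4)\tr h=\cQ_2.
\end{gather}
Recall the quantities $\eta$ and $\theta$ from \eqref{EqIEta} and \eqref{EqGTheta}, and that $\theta\to0$.

\begin{lemma}[Error terms]
\label{LemmaEErr}
  We have $\|\cQ_1\|_2+\|\cQ_2\|_{H^{-1}}\leq C\theta\eta$, and
  \begin{equation}
  \label{EqEErr}
    \|(n,Y,\tr h)\|_{H^1}+\|F_1\|_2+\|F_2\|_{H^{-1}}\leq C\theta\eta.
  \end{equation}
  Moreover, $n$, $\dd n$, $\tr h$, $\dd\tr h$, and $Y$ are bounded in $L^1$, locally uniformly in $T$.
\end{lemma}
\begin{proof}
  Each term of $\cQ_1$ contains a factor of weight $0$, which we estimate in $L^\infty$. A term of $\cQ_2$ without a factor of weight $2$ is $\cO((|v|+|\nabla v|+|\sigma|)^2)$, and thus of size $\theta\eta$ in $L^{6/5}\subset H^{-1}$. A term with a factor of weight $2$ is the sum of $\nabla\cQ_1$ and terms of the previous type. This proves the first claim, and \eqref{EqEErr} follows from \eqref{EqEEll}.

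  Since $v,\sigma\in H^\infty$, every $\cQ_d$ lies in $L^1$. For a tensor $u\in H^\infty$ and $c>0$, Kato's inequality gives $|u|\leq(c-\Delta)^{-1}|(\Delta-c)u|$, and so $\|u\|_1\leq c^{-1}\|(\Delta-c)u\|_1$. We apply this to \eqref{EqEEll} and to the differentiated equations $(\Delta-1)\dd n=\cQ_3$ and $(\Delta-2)\dd\tr h=\cQ_3$.
\end{proof}

\subsection{Volume and equipartition}

Set
\[
  \cK=\|\sigma\|_2^2,\qquad \cP=\tfrac14\la Lh,h\ra,\qquad \cC=\la\sigma,h\ra,\qquad \cV=\int(\dd g-\dd\gamma),
\]
where $\dd g$ and $\dd\gamma$ are the volume densities. The last integral converges absolutely since $\tr h\in L^1$. By \eqref{EqGCoerc} and \eqref{EqEErr}, $\cK+\cP$ is comparable to $\eta^2$ for large $T$, and $|\cC|\leq2\sqrt{\cK\cP}$.

\begin{lemma}[Energy identities]
\label{LemmaEId}
  Up to errors of size $\cO(\theta\eta^2)$, we have
  \[
    4\cV=\cK+\cP,\qquad \pa_T\cV=-\cK,\qquad \pa_T\cC=2\cK-2\cP-2\cC.
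  \]
\end{lemma}
\begin{proof}
  Let $g_t=\gamma+th$. The first variation of the Einstein--Hilbert density is
  \[
    \pa_t\bigl((R_{g_t}+2)\,\dd g_t\bigr)=\Bigl(-\la\sG(g_t),h\ra_{g_t}+\dv_{g_t}\bigl(\dv_{g_t}h-\dd\tr_{g_t}h\bigr)\Bigr)\dd g_t.
  \]
  The $1$-form inside the divergence is $-\frac12\dd\tr h+\cQ_1\in L^1$, so the divergence integrates to zero. Furthermore, $\sG(g_t)=\frac t2(Lh-\frac12(\tr Lh)\gamma)+\cQ_2$, where $\tr Lh=(4-\Delta)\tr h$. We integrate over $\Hyp$ and $t\in[0,1]$, and use $R_g+2=|\sigma|_g^2-4$ and Lemma~\ref{LemmaEErr}, to obtain
  \[
    \int|\sigma|_g^2\,\dd g-4\cV=-\tfrac14\la Lh,h\ra+\cO(\theta\eta^2).
  \]
  This is the first identity.

  Next, $\pa_T\dd g=(3n+\dv_gY)\,\dd g$, and $3n=\Delta_gn-N|\sigma|_g^2$. As $Y$ and $\dd n$ are integrable, the divergences do not contribute, and
  \[
    \pa_T\cV=-\int N|\sigma|_g^2\,\dd g=-\cK+\cO(\theta\eta^2).
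  \]
  The third identity follows from \eqref{EqEEvo} and \eqref{EqEErr}.
\end{proof}

We stress that \eqref{EqEErr} controls $(F_1,F_2)$ only in a norm which is one derivative weaker than the energy norm. This suffices for $\cC$, and the volume identity makes it unnecessary to differentiate $\cK+\cP$.

\begin{proof}[Proof of Theorem~\ref{ThmILog}]
  Fix $a\in(0,1)$, and let $\cE_a=4\cV+a\cC$. We have
  \[
    \cK+\cP+a\cC\geq\cK+\cP-2a\sqrt{\cK\cP}\geq\max\Bigl((1-a)(\cK+\cP),\ \sqrt{1-a^2}\,|\cK-\cP|\Bigr),
  \]
  where the last bound uses $(\cK+\cP)^2=(\cK-\cP)^2+4\cK\cP$ and Cauchy--Schwarz. Since $\theta\to0$, it follows that $\cE_a$ is comparable to $\eta^2$ for large $T$. Lemma~\ref{LemmaEId} gives
  \[
    \pa_T\cE_a+2\cE_a=2(1-a)(\cP-\cK)+\cO(\theta\eta^2),
  \]
  and hence, for all large $T$,
  \[
    |\pa_T\cE_a+2\cE_a|\leq3\sqrt{1-a}\;\cE_a.
  \]
  Either $\cE_a$ vanishes for all large $T$, or it is eventually positive and we can integrate this inequality. Letting $a\to1$, we get $\eta=\tau^{-1+o(1)}$ in the second case. Finally, \eqref{EqGInterp}, \eqref{EqGDer}, and $\ell\geq\tau^{-1}$ give $\|v\|_\infty^3\leq C\tau\eta^2\leq C_\eps\tau^{-1+3\eps}$.
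\end{proof}

\section{Higher regularity}
\label{SR}

We now assume that $\lambda=\tau^\delta$, where we may take $0<\delta\leq\frac12$. Thus $\ell^{-1}=\tau^{1-\delta}$. In \S\ref{SsRExp} we encode the growth of derivatives in a convex sequence of exponents. We recover the gain due to dispersion in \S\ref{SsRStr}, and show in \S\ref{SsRPf} that all exponents vanish.

We write $A\lessapprox B$ if for every $\eps>0$ we have $A\leq C_\eps\tau^\eps B$ for all $T\geq T_0$. \emph{Norms in this section are uniformly local} unless stated otherwise. That is, for a function space $X$ we put
\[
  \|u\|_X=\sup_{x\in\Hyp}\|u(T)\|_{X(B(x,1))},\qquad
  \|u\|_{L^pX}=\sup_{x\in\Hyp}\|u\|_{L^p([T,T+1];X(B(x,1)))}.
\]
Using balls of another fixed radius gives equivalent norms.

\subsection{Growth exponents}
\label{SsRExp}

For $j\geq0$, let $\alpha_j$ be the smallest nonnegative number for which
\[
  \|v\|_{H^{j+1}}+\|\sigma\|_{H^j}\lessapprox\tau^{-1+\alpha_j}.
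\]
Theorem~\ref{ThmILog} gives $\alpha_0=0$, and \eqref{EqGDer} gives $\alpha_j\leq1+(1-\delta)(j+1)$. By interpolation of Sobolev norms, the sequence $\alpha_j$ is convex. Its increments are therefore nondecreasing, and none of them can exceed $1-\delta$. Thus
\begin{equation}
\label{EqRConvex}
  \alpha_j\leq\alpha_{j+1}\leq\alpha_j+1-\delta,\qquad \alpha_i+\alpha_j\leq\alpha_{i+j}.
\end{equation}
For $p\in\{2,\infty\}$ and $s\geq0$, consider the statement
\[
  \cH(p,s):\qquad \|u\|_{L^pL^\infty}\lessapprox\tau^{-1+\alpha_j+s}\quad\text{for every $j$ and every factor $u$ of weight $j$}.
\]
The embedding $H^2\subset L^\infty$ and \eqref{EqRConvex} show that $\cH(\infty,1-\delta)$ holds, and hence so does $\cH(2,1-\delta)$.

\begin{lemma}[Source terms]
\label{LemmaRSource}
  If $\cH(p,s)$ holds, then for all $j\geq0$,
  \begin{equation}
  \label{EqRSource}
    \|(n,Y)\|_{L^pH^{j+2}}+\|F_1\|_{L^pH^{j+1}}+\|F_2\|_{L^pH^j}\lessapprox\tau^{-1}+\tau^{-2+\alpha_{j+1}+s}.
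  \end{equation}
  In particular, the left hand side is $\lessapprox\tau^{-1}+\tau^{-1+\alpha_j+s-\delta}$.
\end{lemma}
\begin{proof}
  Let $d\geq1$, and consider a term of $\cQ_d$ with factors $u_1,u_2,\ldots$ of weights $j_1\geq j_2\geq\cdots$. We have
  \[
    \|u_1\|_{L^\infty L^2}\lessapprox\tau^{-1+\alpha_{\max(j_1-1,0)}},\qquad
    \|u_2\|_{L^pL^\infty}\lessapprox\tau^{-1+\alpha_{j_2}+s},
  \]
  and $\|u_i\|_{L^\infty L^\infty}\lessapprox\tau^{\alpha_{j_i}}$ for $i\geq3$ by $\cH(\infty,1-\delta)$. The indices appearing here add up to at most $d-1$. By \eqref{EqRConvex}, therefore,
  \[
    \|\cQ_d\|_{L^pL^2}\lessapprox\tau^{-2+\alpha_{d-1}+s}.
  \]
  Taking $d=j+2$ bounds $\cQ_2$ in $L^pH^j$ and $\cQ_1$ in $L^pH^{j+1}$. Interior elliptic estimates for \eqref{EqEEll}, together with $\|(n,Y)\|_{L^2}\leq\eta\lessapprox\tau^{-1}$, give the bound for $n$ and then for $Y$. The bounds for $F_1$ and $F_2$ follow from \eqref{EqEEvo}.
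\end{proof}

\subsection{Strichartz estimates}
\label{SsRStr}

For $F_1=F_2=0$, the system \eqref{EqEEvo} is the wave equation
\begin{equation}
\label{EqRLin}
  \pa_T^2h+2\pa_Th+Lh=0,\qquad \sigma=\tfrac12\pa_Th,
\end{equation}
on $\Hyp$, with propagation speed $1$. We use the Strichartz estimate for smooth metrics in three space dimensions \cite{Kap,MSS}: on bounded time intervals, and for scalar functions supported in a fixed compact set,
\[
  \|u\|_{L^p_TL^z_x}\leq C\Bigl(\|u(0)\|_{H^1}+\|\pa_Tu(0)\|_{L^2}+\|(\pa_T^2-\Delta)u\|_{L^1_TL^2_x}\Bigr),\qquad \frac1p+\frac1z=\frac12,\quad 2<z<\infty.
\]
For a solution of \eqref{EqRLin}, we apply this to cut-off frame components of $\nabla^jh$ and $\nabla^{j-1}\sigma$. The lower order terms are controlled by the energy estimate, and the constants are uniform since $\Hyp$ is homogeneous. By Duhamel's formula and finite speed of propagation, solutions of \eqref{EqEEvo} therefore satisfy
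\begin{equation}
\label{EqRStr}
  \|\nabla^jh\|_{L^2L^z}+\|\nabla^{j-1}\sigma\|_{L^2L^z}\leq C_{jz}\Bigl(\|h\|_{H^{j+1}}+\|\sigma\|_{H^j}+\|F_1\|_{L^2H^{j+1}}+\|F_2\|_{L^2H^j}\Bigr),
\end{equation}
where the second term on the left is absent for $j=0$.

\begin{lemma}[Dispersive gain]
\label{LemmaRGain}
  The statement $\cH(2,0)$ holds.
\end{lemma}
\begin{proof}
  It suffices to show that $\cH(2,s)$ implies $\cH(2,s')$ for $s'=\max(s-\delta,0)$, since we can start from $s=1-\delta$ and iterate finitely many times. By Lemma~\ref{LemmaRSource}, the left hand side of \eqref{EqRSource} with $p=2$ is $\lessapprox\tau^{-1+\alpha_j+s'}$. Since $H^2\subset L^\infty$, this already gives the required bound for $\nabla^jn$ and $\nabla^jY$.

  Let $u$ be $\nabla^jh$ or $\nabla^{j-1}\sigma$. Then \eqref{EqRStr} gives $\|u\|_{L^2L^z}\lessapprox\tau^{-1+\alpha_j+s'}$ and $\|u\|_{L^2W^{1,z}}\lessapprox\tau^{-1+\alpha_{j+1}+s'}$ for all finite $z>3$. The inequality $\|u\|_{L^\infty}\leq C\|u\|_{L^z}^{1-3/z}\|u\|_{W^{1,z}}^{3/z}$ and \eqref{EqRConvex} imply
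  \[
    \|u\|_{L^2L^\infty}\lessapprox\tau^{-1+\alpha_j+s'+3/z}.
  \]
  Since $z$ is arbitrary, this proves $\cH(2,s')$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmI}}
\label{SsRPf}

\pfstep{The exponents are bounded.} Fix $j\geq1$. For solutions of \eqref{EqRLin}, the global energy
\[
  \|L^{(j+1)/2}h\|_{L^2(\Hyp)}^2+4\|L^{j/2}\sigma\|_{L^2(\Hyp)}^2
\]
is nonincreasing. By \eqref{EqGCoerc} and elliptic regularity, it is equivalent to the square of the global $H^{j+1}\times H^j$ norm. A ball of radius $R$ in $\Hyp$ can be covered by $Ce^{2R}$ unit balls. Using finite speed of propagation, we conclude that uniformly local norms of solutions of \eqref{EqRLin} grow at most by a factor $C_je^R$ in time $R$. The point is that this exponential rate does not depend on $j$.

Apply Duhamel's formula starting at $T_0$, and split the time interval into the pieces $[T_i,T_i+1]$, where $T_i=T_0+i$. Lemmas~\ref{LemmaRSource} and \ref{LemmaRGain} give
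\[
  \|h\|_{H^{j+1}}+\|\sigma\|_{H^j}\lessapprox e^T+\sum_{T_i\leq T}e^{T-T_i}\bigl(e^{-T_i}+e^{(-1+\alpha_j-\delta)T_i}\bigr)\lessapprox\tau+\tau^{-1+\alpha_j-\delta}.
\]
For $n$ and $Y$, we use \eqref{EqRSource} with $p=\infty$, $s=1-\delta$, and $j-1$ in place of $j$. This gives
\[
  \|(n,Y)\|_{H^{j+1}}\lessapprox\tau^{-1}+\tau^{-1+\alpha_j-\delta}.
\]
Altogether, $\alpha_j\leq\max(2,\alpha_j-\delta)$, and so $\alpha_j\leq2$ for all $j$.

\pfstep{Decay of all derivatives.} A bounded convex sequence of nonnegative numbers with $\alpha_0=0$ vanishes identically. By Sobolev embedding, all spatial derivatives of $v$ and $\sigma$ are therefore $\lessapprox\tau^{-1}$ in $L^\infty$.

The same bounds for $\pa_Th$ and $\pa_T\sigma$ follow from \eqref{EqEEvo}. Next, differentiate the first two equations in \eqref{EqEEll} in $T$. The maximum principle and Schauder estimates give $\|u\|_{C^{j+2,1/2}}\leq C\|(\Delta-c)u\|_{C^{j,1/2}}$ for $c>0$ and $u\in H^\infty$. In $\pa_T\cQ_2$, the terms involving $\pa_Tn$ and $\pa_TY$ have at most two spatial derivatives on these quantities, and their coefficients tend to zero in every $C^j$. They can thus be absorbed for large $T$, and we obtain the bounds for $\pa_Tn$ and $\pa_TY$. Repeating this argument proves \eqref{EqIDecay}. The curvature estimate follows since $\bg_0$ is flat, and $\Sigma\cong\Hyp$ by Proposition~\ref{PropGEin}.

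\pfstep{Completeness.} The metrics $g_T$ are complete and locally uniformly equivalent, and $N\leq1$. Hence $\tau\to\infty$ along every future inextendible causal geodesic. Write the tangent vector of such a geodesic as $e\mathbf n+\xi$, where $\mathbf n$ is the future unit normal and $\xi$ is tangent to $\Sigma_\tau$. In terms of the affine parameter $s$,
\[
  \frac{\dd\tau}{\dd s}=\frac eN,\qquad \frac{\dd e}{\dd s}=-\tau(g+\sigma)(\xi,\xi)-e\,\xi(\log N).
\]
For large $\tau$, the tensor $g+\sigma$ is positive definite. Since $|\xi|_{\bg}\leq e$, we get $\frac{\dd}{\dd\tau}\log e\leq\tau^{-1}|\dd N|_g\lessapprox\tau^{-2}$. Thus $e$ is bounded, and $s=\int Ne^{-1}\,\dd\tau$ diverges. This completes the proof.\qed

\begin{rmk}[The endpoint]
\label{RmkREnd}
  The assumption $\delta>0$ was used only in this section. A perturbation of size $\tau^{-1}$ in $H^1$ at frequency $\tau^{1-\delta}$ has size $\tau^{-\delta}$ in $H^2$. The endpoint $\delta=0$ thus corresponds to the regularity of the bounded $L^2$ curvature theorem \cite{KRS}, where Strichartz estimates alone no longer suffice. We expect that the null structure of the equations, which we have not used in this section, is needed to prove \eqref{EqIDecay} under the hypotheses of Theorem~\ref{ThmILog}.
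\end{rmk}

\end{document}
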